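\documentclass[oneside,english]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathsf A}
\newcommand{\F}{\mathsf F}
\newcommand{\K}{\mathcal K}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Rist}{\mathrm{Rist}}
\newcommand{\Ch}{\mathrm{Ch}}

\begin{document}
\title{On rigid stabilizers and characters of groups of homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a double commutator lemma, with a sharp constant, for the characters of any group of homeomorphisms. It implies the known lemmas for normal subgroups and for invariant random subgroups. As an application we classify the indecomposable characters of the topological and alternating full groups of every second countable minimal groupoid of germs on the Cantor set. This contains the classification conjectured by Dudko and Medynets for almost finite systems, and leads to an answer to a question of Zheng on invariant random subgroups. A second application is that the first Grigorchuk group is Hilbert--Schmidt stable.
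\end{abstract}

\maketitle

\section{Introduction}

A \emph{character} of a group $G$ is a positive definite, conjugation invariant function $\chi$ with $\chi(id)=1$. It is \emph{indecomposable} if it is an extreme point of the set of characters. A \emph{tracial representation} of $G$ is a homomorphism $\pi$ to the unitary group of a von Neumann algebra $M$ equipped with a faithful normal tracial state $\tau$. The characters of $G$ are exactly the functions $\tau\circ\pi$. For $L\le G$, let $p(L)\in M$ be the projection onto the $\pi(L)$-invariant vectors.

Characters generalize normal subgroups and invariant random subgroups (IRSs), that is, conjugation invariant probability measures on the space of subgroups \cite{AGV}. Indeed, an IRS $\mu$ defines the character $g\mapsto\mu\{H:g\in H\}$. In this paper we show that the relation between normal subgroups and rigid stabilizers persists for all characters.

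Let $G$ be a group of homeomorphisms of a space $X$, acting faithfully on the left. The \emph{rigid stabilizer} $R(U)$ of $U\subseteq X$ consists of the elements of $G$ that fix $X\setminus U$ pointwise. We write $[a,b]=aba^{-1}b^{-1}$ and $L'=[L,L]$, and say that $g$ \emph{displaces} $U$ if $gU\cap U=\emptyset$. By the classical double commutator lemma \cite[Lemma 4.1]{Ne13}, a normal subgroup containing an element that displaces $U$ contains $R(U)'$.

Zheng \cite[Theorem 1.2]{Z} proved a version for ergodic IRSs of a countable group, with $X$ second countable and Hausdorff. Almost every non-trivial $H$ contains $R(W)'$ for some non-empty open $W$. If no $R(V)$ has a fixed point in the open set $V$, then $W$ can be placed around any point moved by $H$. A version for confined subgroups is due to Le Boudec and Matte Bon \cite{LBMB}. For characters, the earlier results known to us concern particular families of groups \cite{DM13,DM14,GT,DM26}.

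For $U$ open and $k\ge1$, put
\[
D_k(U)=\big\langle R(W)':\ W\subseteq U\text{ open, with $k$ pairwise disjoint $R(U)$-translates}\big\rangle .
\]
This is a normal subgroup of $R(U)$, and $D_1(U)=R(U)'$.

\begin{theorem}[Double commutator lemma for characters]\label{main}
Let $G$ be any group of homeomorphisms of a topological space, and let $\chi=\tau\circ\pi$ be a character of $G$. Suppose that $g$ displaces the open set $U$. Let $k\ge1$ and $p=p(D_k(U))$. Then every projection $e\le 1-p$ in $M$ that commutes with $\pi(R(U))$ satisfies
\[
|\tau(e\pi(g))|\le\frac{\tau(e)}{2k}.
\]
In particular,
\[
|\chi(g)|\le\tau(p)+\frac{1-\tau(p)}{2k}.
\]
\end{theorem}

The constant is optimal for every $k$ (Example \ref{sharp}). If $\chi$ is the indicator of a normal subgroup containing $g$, the case $k=1$ gives $p=1$, which is the classical lemma. Letting $k\to\infty$ gives the following. Call $x\in X$ \emph{locally moved} if $R(V)$ moves $x$ for every open neighborhood $V$ of $x$.

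\begin{corollary}\label{qual}
In the setting of Theorem \ref{main}, suppose that $X$ is Hausdorff.
\begin{description}
\item[(i)] If $\chi$ is not the regular character $\delta_{id}$, then $p(R(W)')\ne0$ for some non-empty open set $W$.
\item[(ii)] If $x$ is locally moved and $gx\ne x$, then $|\chi(g)|\le\sup_{W}\tau(p(R(W)'))$, where $W$ ranges over the open neighborhoods of $x$.
\end{description}
\end{corollary}

For IRSs we obtain a quantitative statement, and with it Zheng's theorem, with the hypothesis on rigid stabilizers needed only at the point considered.

\begin{corollary}\label{irs}
Let $\mu$ be an IRS of a countable group $G$ of homeomorphisms of $X$.
\begin{description}
\item[(i)] If $g$ displaces the open set $U$, then for all $k\ge 1$,
\[
\mu\big\{H:\ g\in H,\ [D_k(U):D_k(U)\cap H]=\infty\big\}\le\frac1{2k}.
\]
\item[(ii)] Suppose that $X$ is second countable and Hausdorff. Then $\mu$-a.e.\ non-trivial $H$ contains $R(W)'$ for some non-empty open $W$. Moreover, for $\mu$-a.e.\ $H$, every locally moved point outside $\Fix(H)$ has such a neighborhood $W$.
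\end{description}
\end{corollary}

\subsection*{Applications to topological full groups}

Let $\G$ be a second countable minimal groupoid of germs, not necessarily Hausdorff, whose unit space $X$ is a Cantor set. Let $\F(\G)$ and $\A(\G)$ be its topological and alternating full groups; definitions are in Section \ref{sec:prelim}. The group $\F(\G)$ maps to the unitary group of the full groupoid $C^*$-algebra $C^*(\G)$, so every tracial state of $C^*(\G)$ restricts to a character.

\begin{theorem}\label{full}
Let $\A(\G)\le\Gamma\le\F(\G)$. The indecomposable characters of $\Gamma$ are $\delta_{id}$ and the functions
\[
g\mapsto\psi(g\A(\G))\,\varphi_1(g)\cdots\varphi_k(g),\qquad k\ge0,
\]
where $\psi$ is an indecomposable character of $\Gamma/\A(\G)$ and $\varphi_1,\dots,\varphi_k$ are extremal tracial states of $C^*(\G)$. The character determines $k$ and $\psi$, and it determines the $\varphi_i$ up to order.
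\end{theorem}

Call $\G$ \emph{essentially free} if the set of points with non-trivial isotropy is null for every invariant probability measure on $X$. Examples are the groupoids of free minimal actions of arbitrary countable groups, and almost finite groupoids \cite[Remark 6.6]{Ma12}. In this case the extremal traces are given by $\varphi(g)=\eta(\Fix(g))$, with $\eta$ an ergodic invariant measure (Lemma \ref{traces}). So the indecomposable characters of $\A(\G)$ other than $\delta_{id}$ are the products
\begin{equation}\label{vershik}
g\mapsto\eta_1(\Fix(g))\cdots\eta_k(\Fix(g)),\qquad k\ge 0.
\end{equation}

The closest earlier result is that of Dudko and Medynets \cite{DM26}, extending \cite{DM13}. They prove this classification for full groups and AF full groups of minimal $\mathbb Z$-systems, and conjecture it for minimal almost finite systems. There $\A(\G)=\F(\G)'$ by \cite{Ma15,Ne19}, so $\psi$ is a homomorphism to the circle, and Theorem \ref{full} gives the conjectured list. No amenability, comparison or freeness is assumed in Theorem \ref{full}. When $\G$ is not essentially free, the list \eqref{vershik} is always incomplete (Remark \ref{nonfree}).

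Zheng \cite[Corollary 1.4]{Z} classified the ergodic IRSs of $\F(\G)'$ for minimal $\mathbb Z^d$-systems, and asked whether the same classification holds for alternating full groups of all minimal groupoids of germs. For a finite set $C$, write $\St_\Gamma(C)$ for its pointwise stabilizer. Write $\St^0_\Gamma(C)$ for the subgroup acting trivially on a neighborhood of $C$.

\begin{theorem}\label{fullirs}
Let $\A(\G)\le\Gamma\le\F(\G)$, and let $\mu\ne\delta_{\{id\}}$ be an ergodic IRS of $\Gamma$. There are $k\ge0$ and ergodic invariant measures $\eta_1,\dots,\eta_k$ on $X$ such that $\Fix(H)$ has the law of $\{x_1,\dots,x_k\}$ under $\eta_1\times\dots\times\eta_k$, and almost surely
\[
\St^0_{\A(\G)}(\Fix(H))\le H\le\St_\Gamma(\Fix(H)).
\]
Moreover, $\G$ is essentially free if and only if the ergodic IRSs of $\A(\G)$ are exactly $\delta_{\{id\}}$ and the stabilizer IRSs of the spaces $(X^k,\eta_1\times\dots\times\eta_k)$, with $k\ge0$ and each $\eta_i$ ergodic.
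\end{theorem}

Topological counterparts of these theorems, involving confined subgroups and symmetric powers of $\G$, were found by Matte Bon \cite{MB}.

\subsection*{Applications to branch groups}

A countable group $\Gamma$ is \emph{Hilbert--Schmidt stable} if every sequence of maps $\Gamma\to\mathrm U(d_n)$ that is asymptotically multiplicative is asymptotically equal to a sequence of homomorphisms. Both conditions are pointwise, in the normalized Hilbert--Schmidt norm. By Hadwin and Shulman \cite[Theorem 4]{HS}, an amenable group has this property if and only if each of its characters is a pointwise limit of normalized traces of finite dimensional unitary representations.

Branch groups have a continuum of indecomposable characters \cite{DG}. Theorem \ref{main} gives enough control to approximate all of them. Density points below refer to the uniform measure and the cylinders on the boundary of the tree.

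\begin{theorem}\label{branch}
Let $\Gamma$ be a countable branch group. Suppose that for each $g\in\Gamma$, the topological boundary of $\Fix(g)$ is countable and contains no density point of $\Fix(g)$. Then every character of $\Gamma$ is a pointwise limit of normalized traces of finite dimensional unitary representations.
\end{theorem}

\begin{corollary}\label{grig}
Every branch group generated by finitely many bounded finite-state automorphisms is Hilbert--Schmidt stable. This includes the first Grigorchuk group and the Gupta--Sidki $p$-groups. The Grigorchuk group $G_\omega$ is Hilbert--Schmidt stable whenever each of $0,1,2$ occurs infinitely often in $\omega$.
\end{corollary}

This is the unitary counterpart of the permutation stability obtained in \cite{Z}. To our knowledge it is new already for the first Grigorchuk group.

\subsection*{Organization of the paper}

Section \ref{sec:tracial} contains three lemmas on representations. Theorem \ref{main} and its two corollaries are proved in Section \ref{sec:rigid}. Section \ref{sec:prelim} prepares for Section \ref{sec:full}, where Theorems \ref{full} and \ref{fullirs} are proved. Section \ref{sec:branch}, on branch groups, depends only on Sections \ref{sec:tracial} and \ref{sec:rigid}.

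\section{Commuting conjugates and random closed sets}\label{sec:tracial}

We use freely that $p(L)\in\pi(L)''$, that $\pi(h)p(L)\pi(h)^*=p(hLh^{-1})$, and that $p(\langle L_1,L_2\rangle)=p(L_1)\wedge p(L_2)$. Up to isomorphism, the triple $(\pi(G)'',\tau,\pi)$ depends only on $\chi$, and $\pi(G)''$ is a factor exactly when $\chi$ is indecomposable.

The main estimate comes from the familiar expression of the tensor flip in matrix units.

\begin{lemma}\label{flip}
Let $P\subseteq M$ be a von Neumann subalgebra and $v\in M$ a unitary such that $vPv^*$ commutes with $P$. Let $(e_{ij})_{i,j=1}^n$ be matrix units in $P$, and put $f=\sum_ie_{ii}$. Then every projection $e\in M$ commuting with $P$ satisfies $|\tau(efv)|\le\tau(ef)/n$.
\end{lemma}

\begin{proof}
Put $\theta(a)=vav^*$ and $\Sigma=\sum_{i,j}e_{ij}\theta(e_{ji})$. Since $P$ and $\theta(P)$ commute, $\Sigma=\Sigma^*=f\Sigma$ and $\Sigma^2=f\theta(f)$. Thus $\|\Sigma\|\le1$. By the trace property, $\tau(e\,e_{ij}ve_{ji})=\tau(e\,e_{jj}v)$. Summing over $i,j$ gives
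\[
n\,\tau(efv)=\tau(e\Sigma v)=\tau(ef\,\Sigma v),
\]
and the last term has modulus at most $\tau(ef)$.
\end{proof}

\begin{lemma}\label{dim}
If $\mathrm U(n)$ contains $k$ pairwise commuting non-abelian subgroups, then $n\ge2k$.
\end{lemma}

\begin{proof}
Decompose $\mathbb C^n$ into irreducible representations of the direct product of the $k$ subgroups. Each summand is a tensor product of $k$ irreducible representations. If $j$ of these have dimension at least $2$, the summand has dimension at least $2^j\ge2j$. Each of the $k$ subgroups contributes such a tensor factor to at least one summand.
\end{proof}

For a Cantor set $X$, let $\K(X)$ be the space of its closed subsets, including $\emptyset$, with the Vietoris topology.

\begin{lemma}\label{closedset}
Let $G$ act on a Cantor set $X$, and let $\pi$ be a tracial representation. Let $(q_U)$ be projections in $M$, indexed by clopen sets, such that $q_\emptyset=1$ and $\pi(g)q_U\pi(g)^*=q_{gU}$. Suppose that $q_{U\cup V}=q_Uq_V$ whenever $U\cap V=\emptyset$.

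Then there are a $G$-invariant probability measure $\nu$ on $\K(X)$ and an equivariant, trace preserving normal embedding $L^\infty(\K(X),\nu)\to M$ that sends the indicator of $\{C:C\cap U=\emptyset\}$ to $q_U$.
\end{lemma}

\begin{proof}
Projections indexed by disjoint sets commute. Splitting $U\cup V$ into three disjoint pieces shows that all the $q_U$ commute and that $q_{U\cup V}=q_Uq_V$ always holds. To a point $\omega$ of the spectrum of the $C^*$-algebra they generate, assign
\[
C(\omega)=X\setminus\bigcup\{U:\omega(q_U)=1\}.
\]
By compactness, $\omega(q_U)=1$ if and only if $U\cap C(\omega)=\emptyset$. So $\omega\mapsto C(\omega)$ is a continuous equivariant injection. Let $\nu$ be the image of the measure defined by $\tau$.
\end{proof}

We write $[S]\in M$ for the projection corresponding to an event $S\subseteq\K(X)$. For example, $q_U=[C\cap U=\emptyset]$.

\section{Properties of characters in connection to rigid stabilizers}\label{sec:rigid}

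\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P=\pi(R(U))''$ and $v=\pi(g)$. Then $vPv^*=\pi(R(gU))''$ commutes with $P$.

We use the type decomposition of the finite algebra $P$ \cite[Chapter V]{Ta}. There are orthogonal central projections $f_1,f_2,\dots,f_\infty$ of $P$ with sum $1$ and the following properties. For finite $n$, we have $Pf_n\cong M_n(C(\Omega_n))$ for a compact, possibly empty, space $\Omega_n$. The algebra $Pf_\infty$ is zero or of type $\mathrm{II}_1$, so for every $n$ it contains $n\times n$ matrix units whose diagonal sums to $f_\infty$. Lemma \ref{flip} gives
\begin{equation}\label{types}
|\tau(ev)|\le\sum_{n<\infty}\frac{\tau(ef_n)}{n}.
\end{equation}

We claim that $f_n\le p$ for $n<2k$. Evaluating $\pi(\cdot)f_n$ at a point of $\Omega_n$ gives a representation $\sigma:R(U)\to\mathrm U(n)$. Suppose that $W\subseteq U$ has pairwise disjoint translates $a_1W,\dots,a_kW$ with $a_i\in R(U)$. The groups $\sigma(R(a_iW))$ commute pairwise, and all are conjugate to $\sigma(R(W))$. By Lemma \ref{dim} they are abelian. Hence $\sigma$ is trivial on $D_k(U)$. As the point of $\Omega_n$ was arbitrary, $\pi(d)f_n=f_n$ for all $d\in D_k(U)$, proving the claim.

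Thus $ef_n=0$ for $n<2k$, and \eqref{types} gives the first inequality. Since $D_k(U)$ is normal in $R(U)$, the projection $1-p$ commutes with $P$. Taking $e=1-p$ gives the second inequality.
\end{proof}

\begin{example}\label{sharp}
Let $L=\Sym(3)\wr\mathbb Z/k$, and let $G=L\wr\mathbb Z/2$ act naturally on $6k$ points. Let $U$ be one of the two halves, so that $R(U)=L$ and $D_k(U)\ge\Alt(3)^k$. The sum of the two dimensional irreducible representations of the $k$ copies of $\Sym(3)$ is a representation $\rho$ of $L$ of dimension $2k$, without $\Alt(3)^k$-invariant vectors. In the representation $\rho\otimes\rho$ of $G$ we therefore have $p=0$. The element exchanging the halves acts as the flip, whose normalized trace is $1/(2k)$.
\end{example}

\subsection{Containment of derived subgroups of rigid stabilizers}

A \emph{nest} in $U$ is a sequence of non-empty open sets $U\supseteq V_1\supseteq V_2\supseteq\cdots$ together with elements $a_j\in R(V_j)$ displacing $V_{j+1}$. Suppose that $X$ is Hausdorff. If all non-empty open sets have non-trivial rigid stabilizers, induction produces a nest in every non-empty open set. If $x\in U$ is locally moved, it produces a nest in $U$ with $x\in V_j$ for all $j$.

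\begin{lemma}\label{nest}
Let $(V_j,a_j)$ be a nest in $U$.
\begin{description}
\item[(i)] $R(V_k)'\le D_k(U)$ for all $k$.
\item[(ii)] If $H\le G$ and $H\cap R(V_k)'$ has finite index in $R(V_k)'$, then $H\ge R(V_m)'$ for some $m$.
\end{description}
\end{lemma}

\begin{proof}
For $j<k$ we have $a_jV_k\subseteq V_j\setminus V_{j+1}$. So $V_k,a_1V_k,\dots,a_{k-1}V_k$ are disjoint, which proves (i).

For (ii) we use the classical argument in the following form. If $L\le R(V)$ normalizes a subgroup $N$ and some $a\in N$ displaces $V$, then $L'\le N$. Indeed, $[b,c]=[[b,a],c]\in N$ for $b,c\in L$.

The element $b_j=[a_{j+1},a_j]\in R(V_j)'$ agrees with $a_{j+1}$ on $V_{j+1}$, so $b_jV_{j+2}\subseteq V_{j+1}\setminus V_{j+2}$. Let $N$ be the normal core of $H\cap R(V_k)'$ in $R(V_k)'$. It has finite index, so $b_i^{-1}b_j\in N$ for some $k\le i<j$. Put $l=j+2$. Then $b_iV_l$ misses $V_{i+2}$, whereas $b_jV_l\subseteq V_{i+2}$. So $b_i^{-1}b_j$ displaces $V_l$. Taking $L=R(V_l)'$ shows that the second derived subgroup $R(V_l)''$ is contained in $N$.

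Next, $[b_{l+2},b_l]\in R(V_l)''$ agrees with $b_{l+2}$ on $V_{l+2}$, hence displaces $V_{l+4}$. Since $R(V_{l+4})$ normalizes $R(V_l)''$, we get $R(V_{l+4})'\le R(V_l)''\le H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{qual}]
If $g$ displaces $U$ and $(V_j,a_j)$ is a nest in $U$, then Theorem \ref{main} and Lemma \ref{nest}(i) give
\[
|\chi(g)|\le\tau(p(R(V_k)'))+\frac1{2k}\qquad\text{for all }k.
\]
For (ii), take a nest around $x$. Part (i) is trivial if $R(W)=\{id\}$ for some non-empty open $W$. Otherwise choose $g\ne id$ with $\chi(g)\ne0$, and a nest in a non-empty open set displaced by $g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{irs}]
By \cite{AGV}, $\mu$ is the law of the stabilizer $G_y$ for a probability measure preserving action $G\curvearrowright(Y,m)$ on a standard space. Let $M$ be the von Neumann algebra of the orbit equivalence relation \cite{FM}, acting on $\int^\oplus\ell^2(Gy)\,dm(y)$. It contains $L^\infty(Y)$ and the permutation unitaries $\pi(h)$, and $\tau(1_S\pi(h))=m\{y\in S:hy=y\}$.

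Let $S$ be the set of points with infinite $D_k(U)$-orbit. It is $R(U)$-invariant, so $e=1_S$ commutes with $\pi(R(U))$. A $D_k(U)$-invariant square summable function vanishes on infinite orbits, so $ep(D_k(U))=0$. Theorem \ref{main} gives $m\{y\in S:gy=y\}\le1/(2k)$, which is (i).

Fix a countable base of $X$. By (i), a.e.\ $H$ has the following property: for every basic open set $U$ displaced by an element of $H$, some $D_k(U)$ contains $D_k(U)\cap H$ with finite index. By Lemma \ref{nest}, such an $H$ contains $R(V_m)'$ for some $m$, for any nest $(V_j,a_j)$ in $U$. Choosing nests as in the preceding proof gives (ii).
\end{proof}

\section{Preliminaries on topological full groups}\label{sec:prelim}

\subsection{Definitions}

In this section and the next, $\G$ is a second countable \'etale groupoid whose unit space $X$ is a Cantor set. It is \emph{minimal}, meaning that all orbits are dense. It is a \emph{groupoid of germs}, meaning that an arrow is determined by the germ of the local homeomorphism it induces. Arrows are composed from right to left.

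A \emph{bisection} is a compact open subset $B\subseteq\G$ on which the source and range maps $\mathsf s,\mathsf r$ are injective. We write $Bx$ and $BW$ for images under the induced homeomorphism, and $B|_W$ for the restriction. The bisections with source and range $X$ form the countable group $\F(\G)$.

Following Nekrashevych \cite{Ne19}, in slightly different notation, a \emph{multisection} of degree $d$ is a tuple $(B_1,\dots,B_d)$ of bisections with a common non-empty source and pairwise disjoint ranges. The ranges are its \emph{components}. It defines an embedding $\Sym(d)\to\F(\G)$, in which $\sigma$ acts as $B_{\sigma(i)}B_i^{-1}$ on $\mathsf r(B_i)$ and trivially off the components. Images of cycles of length three are called \emph{$3$-cycles}.

Arrows with a common source and distinct ranges always extend to a multisection with arbitrarily small components. Also, each orbit meets each non-empty open set in infinitely many points. We use both facts without comment.

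For $U$ open, let $\A_U$ be the group generated by the $3$-cycles supported in $U$, and put $\A=\A(\G)=\A_X$. Then $g\A_Ug^{-1}=\A_{gU}$ for $g\in\F(\G)$, and $\A_U$ is the union of the groups $\A_V$ with $V\subseteq U$ clopen. For $U$ non-empty and clopen, $\A_U$ is infinite and has no fixed point in $U$. It is simple by \cite[Theorem 1.1]{Ne19}, applied to the restriction $\G|_U$.

\subsection{Rigid stabilizers}

The next lemma is standard; compare \cite{Ne19,MB} and \cite[Lemma 4.8]{Z}.

\begin{lemma}\label{basic}
\begin{description}
\item[(i)] If $U,V$ are clopen and $U\cap V\ne\emptyset$, then $\A_{U\cup V}=\langle\A_U,\A_V\rangle$.
\item[(ii)] Let $\gamma_1,\dots,\gamma_k$ be arrows with distinct sources and distinct ranges. Then every coset of $\A$ in $\F(\G)$ has an element containing all the $\gamma_i$.
\end{description}
\end{lemma}

\begin{proof}
(i) By compactness, a $3$-cycle supported in $U\cup V$ is a product of restrictions $t$ with the following property. The multisection of $t$ extends to one of degree $6$, in which every component lies in $U$ or in $V$, and three components lie in $U\cap V$. Now use $\Alt(I\cup J)=\langle\Alt(I),\Alt(J)\rangle$ for finite sets with $|I\cap J|\ge3$.

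(ii) After translating, we may assume that the coset is $\A$. Choose $y_i,y_i'$ in the orbit of $\mathsf s(\gamma_i)$, all distinct and different from all the sources and ranges. Write $\gamma_i=\beta_i\alpha_i$ with $\mathsf r(\alpha_i)=y_i$. A product $a$ of disjoint $3$-cycles, supported near the triples $\{\mathsf s(\gamma_i),y_i,y_i'\}$, contains all the $\alpha_i$. Likewise some $b\in\A$ contains all the $\beta_i$. Take $ba$.
\end{proof}

\begin{lemma}\label{germ}
For every finite $C\subseteq X$, we have $\St^0_\A(C)=\A_{X\setminus C}$.
\end{lemma}

\begin{proof}
The inclusion $\supseteq$ is clear. For the converse it suffices to treat $C=\{x\}$; further points are then removed one at a time by applying this case to restrictions $\G|_U$ with $U$ clopen.

Let $g=t_m\cdots t_1$ be trivial near $x$, where the $t_i$ are $3$-cycles. Put $x_0=x$ and $x_i=t_ix_{i-1}$. Choose $y,w$ in the orbit of $x$ so that, for each $i$, the $\langle t_i\rangle$-orbits of $x_{i-1}$, $y$ and $w$ are pairwise disjoint. Choose bisections $B_0,B'$ whose common source $W$ is a small clopen neighborhood of $y$, with $B_0y=x$ and $B'y=w$. Put $B_i=t_iB_{i-1}$. For $W$ small, $B_m=B_0$.

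Let $\sigma_i$ be the $3$-cycle of the multisection $(W,B_i,B')$ that maps $W$ to $B_iW$. Then $\sigma_m=\sigma_0$, so
\[
\sigma_0^{-1}g\sigma_0=h_m\cdots h_1,\qquad h_i=\sigma_i^{-1}t_i\sigma_{i-1}.
\]
We claim that each $h_i$ lies in $\A_{X\setminus W}$. This gives $g\in\A_{X\setminus B_0W}\le\A_{X\setminus\{x\}}$, as required.

Fix $i$ and put $t=t_i$. A $3$-cycle is trivial near each of its fixed points. Therefore, for $W$ small, the distinct bisections among
\[
t^j|_W,\quad t^jB_{i-1},\quad t^jB'\qquad(j=0,1,2)
\]
form a multisection. The union $O$ of its components is $t$-invariant. Write $t=t't''$, with $t'$ supported in $O$ and $t''$ supported in $X\setminus O$. Then $t''$ is trivial or a $3$-cycle, so $t''\in\A_{X\setminus W}$.

The elements $t',\sigma_{i-1},\sigma_i$ lie in the alternating group of this multisection. The product $\sigma_i^{-1}t'\sigma_{i-1}$ fixes the component $W$. It is thus an even permutation of the other components, and lies in $\A_{X\setminus W}$. Since $h_i=\sigma_i^{-1}t'\sigma_{i-1}t''$, the claim follows.
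\end{proof}

\subsection{Traces of the groupoid}

We use the description of $C^*(\G)$ by generators and relations (see \cite{Ex}). It is the universal $C^*$-algebra generated by the bisections, with their products, with $B^*=B^{-1}$ and $X=1$, and with $B\cup B'=B+B'$ for disjoint $B,B'$ whose union is a bisection. From now on \emph{trace} means tracial state.

The clopen subsets of $X$ generate a copy of $C(X)$, so a trace $\varphi$ restricts to an invariant probability measure $\eta_\varphi$ on $X$. This measure has no atoms, since orbits are infinite. If $\varphi$ is extremal then $\eta_\varphi$ is ergodic, since invariant Borel sets give central projections in the GNS algebra.

Conversely, an invariant measure $\eta$ defines two traces,
\[
\varphi_\eta(B)=\eta\{x\in\mathsf s(B):Bx=x\},\qquad\varphi^0_\eta(B)=\eta(B\cap X).
\]
They come from the representations on orbits and on source fibers; see \cite{MS} for the non-Hausdorff setting. The GNS algebra of $\varphi_\eta$ is the algebra of the orbit equivalence relation, so $\varphi_\eta$ is extremal exactly when $\eta$ is ergodic \cite{FM}. The following fact is well known.

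\begin{lemma}\label{traces}
If $\G$ is essentially free, every trace $\varphi$ of $C^*(\G)$ equals $\varphi_\eta$ with $\eta=\eta_\varphi$.
\end{lemma}

\begin{proof}
Up to an $\eta$-null set, $\mathsf s(B)$ is a countable disjoint union of clopen sets $V$ such that either $B|_V=V$ or $BV\cap V=\emptyset$. Accordingly $\varphi(B|_V)$ is $\eta(V)$ or $0$. Sum over $V$ in the GNS algebra.
\end{proof}

\section{Applications to characters and IRSs of topological full groups}\label{sec:full}

Fix $\A\le\Gamma\le\F(\G)$ and put $Q=\Gamma/\A$. Given a tracial representation of $\Gamma$, write $p_U=p(\A_U)$ for $U$ clopen. Projections of this kind are also a main tool in \cite{DM13,DM26}.

\subsection{The random closed set of a character}

\begin{proposition}\label{mult}
If $U,V$ are disjoint clopen sets, then $p_{U\cup V}=p_Up_V$.
\end{proposition}

\begin{proof}
Assume that $U$ and $V$ are non-empty. The projections $p_U,p_V$ commute, and $q=p_Up_V\ge p_{U\cup V}$. For $n\ge3$, choose a multisection with $n$ components in $U$ and one in $V$. It gives subgroups $\Alt(n)\le\A_U$ and $\Alt(n+1)\le\A_{U\cup V}$. Put $e=p(\Alt(n))$ and $z=p(\Alt(n+1))$.

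The action of $\Alt(n+1)$ on $n+1$ points is $2$-transitive. So the only non-trivial irreducible representation of $\Alt(n+1)$ with $\Alt(n)$-invariant vectors has dimension $n$, and those vectors form a line. On the group algebra, $\tau\circ\pi$ is a convex combination of normalized irreducible traces. Hence $\tau(e-z)\le1/n$.

If $t\in\Alt(n+1)$ is a $3$-cycle moving the last component, then $tU$ meets both $U$ and $V$. By Lemma \ref{basic}(i), the groups $\A_U$, $t\A_Ut^{-1}$ and $\A_V$ generate $\A_{U\cup V}$. Thus $q\wedge z=p_{U\cup V}$. Also $q\vee z\le e$. Kaplansky's formula gives
\[
\tau(q)-\tau(p_{U\cup V})=\tau(q\vee z)-\tau(z)\le1/n .
\]
Let $n\to\infty$ and use faithfulness of $\tau$.
\end{proof}

By Lemma \ref{closedset}, each character $\chi$ of $\Gamma$ determines an invariant measure $\nu_\chi$ on $\K(X)$, with $p_U=[C\cap U=\emptyset]$. Taking direct sums shows that $\chi\mapsto\nu_\chi$ is affine.

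The next proposition was proved for AF groupoids in \cite[Lemma A.1]{Z}. Related rigidity results for random closed sets appear in \cite{KS}.

\begin{proposition}\label{finite}
Let $\nu$ be an $\A$-invariant probability measure on $\K(X)$. Then $\nu$-a.e.\ $C$ is finite or equal to $X$. If it is finite, its points lie in pairwise distinct orbits.
\end{proposition}

\begin{proof}
Fix a non-empty clopen set $V$. Its complement is covered by finitely many clopen sets $W$, each being a component of a $3$-cycle whose other two components lie in $V$. For the first assertion it suffices to show that $\{C:C\cap V=\emptyset,\ |C\cap W|=\infty\}$ is null.

Given a clopen partition $\mathcal P$ of $W$, the corresponding restrictions of the $3$-cycle generate a group $L\cong(\mathbb Z/3)^{\mathcal P}$. Let $S_{\mathcal P,n}$ be the event that $C$ misses $V$ and meets at least $n$ cells of $\mathcal P$. If $C$ and $aC$ both belong to $S_{\mathcal P,n}$, with $a\in L$, then $a$ is trivial on every cell met by $C$. So for any closed set $C$, the proportion of $a\in L$ with $aC\in S_{\mathcal P,n}$ is at most $3^{-n}$. Invariance gives $\nu(S_{\mathcal P,n})\le3^{-n}$. These events increase as $\mathcal P$ is refined. Let the mesh tend to $0$, and then let $n\to\infty$.

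For the second assertion we may assume that $|C|=k$ almost surely. Ordering $C$ uniformly at random gives an $\A$-invariant measure $\tilde\nu$ on $k$-tuples of distinct points. Fix $i\ne j$ and a bisection $B$, and let $S$ be the set of such tuples $z$ with $z_j=Bz_i$.

Let $N\ge1$. By Lemma \ref{basic}(ii), $S$ has a countable Borel partition $(S_a)$ with elements $g_{a,1},\dots,g_{a,N}\in\A$ as follows: for $z\in S_a$, they fix $z_l$ for all $l\ne j$ and send $z_j$ to $N$ distinct points. A tuple in $S$ is determined by its coordinates other than the $j$-th, so all the sets $g_{a,r}S_a$ are pairwise disjoint. Hence $N\tilde\nu(S)\le1$, and $S$ is null. Countably many bisections cover $\G$, so the assertion follows.
\end{proof}

For $0\le k<\infty$, let $\Ch_k$ be the set of characters of $\Gamma$ with $|C|=k$ for $\nu_\chi$-a.e.\ $C$. Let $\Ch_\infty$ be the set of those with $\nu_\chi=\delta_X$. These are disjoint faces of the set of characters. The projections $[\,|C|=k\,]$ and $[C=X]$ are central in $\pi(\Gamma)''$, so every indecomposable character lies in one of these faces.

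Here the double commutator lemma enters. If $\chi\in\Ch_\infty$, then $p_U=0$ for all non-empty clopen $U$. Since $\A_U$ is perfect, $\A_U\le R(W)'$ whenever $U\subseteq W$. So $\chi=\delta_{id}$ by Corollary \ref{qual}(i). Conversely $\delta_{id}\in\Ch_\infty$, because the groups $\A_U$ are infinite. Thus
\begin{equation}\label{infty}
\Ch_\infty=\{\delta_{id}\}.
\end{equation}

\subsection{Proof of Theorem \ref{full}}

With maximal tensor products, put
\[
\mathfrak B_k=C^*(Q)\otimes C^*(\G)^{\otimes k},\qquad\iota_k(g)=g\A\otimes g\otimes\dots\otimes g\quad(g\in\Gamma).
\]
The traces of $\mathfrak B_k$ form a metrizable Choquet simplex. Its extreme points are the products $\psi\otimes\varphi_1\otimes\dots\otimes\varphi_k$ of extremal traces. This is because commuting subalgebras that generate a finite factor are themselves factors, and the trace is multiplicative across them; conversely, a tensor product of factors is a factor. Call a trace \emph{symmetric} if it is invariant under permuting the $k$ copies of $C^*(\G)$.

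\begin{proposition}\label{bij}
The map $T\mapsto T\circ\iota_k$ is an affine bijection from the symmetric traces of $\mathfrak B_k$ onto $\Ch_k$. If $\eta_T$ is the measure on $X^k$ induced by $T$, then $\nu_{T\circ\iota_k}$ is the image of $\eta_T$ under $z\mapsto\{z_1,\dots,z_k\}$.
\end{proposition}

\begin{proof}
For $k=0$, both sides are the characters of $Q$. Let $k\ge1$.

\textbf{Step I} (The image lies in $\Ch_k$). Let $T$ be a symmetric trace with GNS algebra $(M,\tau)$, and let $\pi$ be induced by $\iota_k$. Then $M\supseteq L^\infty(X^k,\eta_T)$. We claim that
\begin{equation}\label{pU}
p_U=1_{(X\setminus U)^k}.
\end{equation}
The inequality $\ge$ holds because elements of $\A_U$ are trivial in $Q$ and restrict to units on $X\setminus U$.

For the converse, fix $i$ and an odd $n\ge3$, and let $e_W$ be the indicator of $\{z:z_i\in W\}$. Partition $U$ into clopen sets $W$, each a component of a multisection of degree $n$ inside $U$. For such a $W$, let $c\in\A_U$ be an $n$-cycle of that multisection. For $0<j<n$, the unitary $\pi(c^j)$ conjugates $e_W$ to a projection orthogonal to it, so $\tau(e_W\pi(c^j))=0$. Therefore
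\[
\tau(e_Wp_U)\le\tau(e_W\,p(\langle c\rangle))=\tau(e_W)/n.
\]
Summing over $W$ and letting $n\to\infty$ gives $e_Up_U=0$ for each $i$. This proves \eqref{pU}, and with it the formula for $\nu_{T\circ\iota_k}$.

By the extremal decomposition of $T$, the measure $\eta_T$ is an integral of products of atomless measures. So the coordinates are almost surely distinct, and $T\circ\iota_k\in\Ch_k$.

\textbf{Step II} (Injectivity). Let $U_1,\dots,U_k$ be disjoint clopen sets and $g\in\Gamma$. By \eqref{pU} and symmetry,
\begin{equation}\label{recover}
k!\;T\big(\iota_k(g)1_{U_1\times\dots\times U_k}\big)=\tau\Big(\pi(g)\prod_{i=1}^k(1-p_{U_i})\Big).
\end{equation}
The right side depends only on $T\circ\iota_k$.

Now fix $q\in Q$ and bisections $B_1,\dots,B_k$. Let $O$ be the open set of $z\in\prod_i\mathsf s(B_i)$ for which the $z_i$ are distinct and the $B_iz_i$ are distinct. By Fubini's theorem, its complement in $\prod_i\mathsf s(B_i)$ is $\eta_T$-null for every $T$. By Lemma \ref{basic}(ii), $O$ is a countable disjoint union of clopen boxes $U_1\times\dots\times U_k$ such that the $U_i$ are disjoint and $B_i|_{U_i}=g|_{U_i}$ for all $i$, for some $g\in q$ depending on the box. So $T(q\otimes B_1\otimes\dots\otimes B_k)$ is a sum of terms determined by \eqref{recover}. These elements span a dense subspace of $\mathfrak B_k$, which proves injectivity.

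\textbf{Step III} (Ordering the points). Let $\chi=\tau\circ\pi\in\Ch_k$. Let $Z\subseteq X^k$ be the Borel set of tuples whose coordinates lie in distinct orbits, and let $\mathcal B$ be the algebra of bounded Borel functions on $Z$. By Proposition \ref{finite}, averaging over the $k!$ orderings of $C$ defines a $\Gamma$-equivariant map
\[
E:\mathcal B\to L^\infty(\K(X),\nu_\chi)\subseteq M.
\]
On the algebraic crossed product $\mathcal B\rtimes\Gamma$, with canonical unitaries $u_g$, define
\[
\tilde\tau(fu_g)=\tau(E(f)\pi(g)).
\]
For $a=\sum_jf_ju_{g_j}$ we have
\[
\tilde\tau(a^*a)=\sum_{i,j}\tau\big(\pi(g_i)^*E(\bar f_if_j)\pi(g_j)\big)\ge0,
\]
since the matrix $(E(\bar f_if_j))_{i,j}$ is positive.

We check that $\tilde\tau$ is tracial. It is invariant under conjugation by each $u_h$. For $f,f_1\in\mathcal B$,
\[
\tilde\tau(f_1fu_g)-\tilde\tau(fu_gf_1)=\tau(b\pi(g)),\qquad b=E\big(f\cdot(f_1-f_1\circ g^{-1})\big).
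\]
If $gC=C$ and the points of $C$ lie in distinct orbits, then $g$ fixes $C$ pointwise. So $b$ vanishes on $\{gC=C\}$. The event $\{gC\ne C\}$ is a countable disjoint union of Borel sets $S$ with $gS\cap S=\emptyset$. For each of them, $\tau([S]b\pi(g))=\tau([S]b\pi(g)[S])=0$. Hence $\tau(b\pi(g))=0$.

The crossed product is spanned by unitaries, so the GNS construction gives a tracial von Neumann algebra $(\tilde M,\tilde\tau)$. In it, $S\mapsto1_S$ is countably additive and $\tilde\tau(u_g)=\chi(g)$. We claim that
\begin{equation}\label{local}
u_h1_S=1_S\quad\text{if $h\in\A$ is trivial near all coordinates of all $z\in S$.}
\end{equation}
By Lemma \ref{germ}, $E(1_S)$ is supported on the union of the events $\{C\cap U=\emptyset\}$ with $U$ clopen and $h\in\A_U$. For such $U$ we have $p_U\pi(h)=p_U$. Thus $E(1_S)\pi(h)=E(1_S)$, that is, $\tilde\tau(1_Su_h)=\tilde\tau(1_S)$. This gives $\|u_h1_S-1_S\|_2=0$.

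\textbf{Step IV} (Surjectivity). Let $q\in Q$ and let $B_1,\dots,B_k$ be bisections. For $z\in Z\cap\prod_i\mathsf s(B_i)$, the points $B_iz_i$ are distinct. By Lemma \ref{basic}(ii), this set has a countable Borel partition $(S_a)$, with elements $g_a\in q$, such that $g_a$ and $B_i$ have the same germ at $z_i$ for all $z\in S_a$ and all $i$. The sets $g_aS_a$ are disjoint, so
\[
\rho(q,B_1,\dots,B_k)=\sum_au_{g_a}1_{S_a}
\]
converges strongly to a partial isometry in $\tilde M$. By \eqref{local}, it does not depend on the choices.

A product of two such sums is a sum of the same kind for the componentwise product of the data. The same holds for adjoints, and for disjoint unions in any one $B_i$. Consequently $\rho$ gives pairwise commuting unital representations of $C^*(Q)$ and of the $k$ copies of $C^*(\G)$. They define a homomorphism $\rho:\mathfrak B_k\to\tilde M$ with $\rho(\iota_k(g))=u_g$. The symmetrization $T$ of $\tilde\tau\circ\rho$ satisfies $T\circ\iota_k=\chi$.
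\end{proof}

\begin{proof}[Proof of Theorem \ref{full}]
The indecomposable characters are the extreme points of the disjoint faces $\Ch_k$, $0\le k\le\infty$. The case $k=\infty$ is \eqref{infty}.

For finite $k$, uniqueness of the Choquet decomposition identifies symmetric traces with $\Sym(k)$-invariant probability measures on the extremal traces of $\mathfrak B_k$. The extreme ones are the uniform measures on orbits. So the extreme symmetric traces correspond bijectively to the data of $\psi$ and an unordered tuple $\varphi_1,\dots,\varphi_k$. Proposition \ref{bij} sends this trace to $g\mapsto\psi(g\A)\prod_i\varphi_i(g)$.
\end{proof}

\subsection{Invariant random subgroups}

\begin{proof}[Proof of Theorem \ref{fullirs}]
Use the representation from the proof of Corollary \ref{irs}, with character $\chi$. The group $\A_U$ has no proper subgroup of finite index, so its orbits are singletons or infinite. Hence $p_U$ is the indicator of $\{y:\A_U\le\Gamma_y\}$. By Proposition \ref{mult}, for a.e.\ $H$ the family of clopen sets $U$ with $\A_U\le H$ is closed under finite unions.

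Every point of $X$ is locally moved. By Corollary \ref{irs}(ii), this family therefore covers $X\setminus\Fix(H)$. Compactness now gives, almost surely,
\[
\A_U\le H\iff U\cap\Fix(H)=\emptyset .
\]
So $\nu_\chi$ is the law of $\Fix(H)$, and it is ergodic. Since $\mu\ne\delta_{\{id\}}$, Proposition \ref{finite} shows that $\chi\in\Ch_k$ for a finite $k$. Lemma \ref{germ} gives the stated inclusions.

By Proposition \ref{bij} and the extremal decomposition of $T$, the measure $\nu_\chi$ is an integral of images of products $\eta_1\times\dots\times\eta_k$ of ergodic measures. These images are invariant, so by ergodicity $\nu_\chi$ is one of them.

Each such product is $\A$-ergodic. Indeed, it is concentrated on the set $Z$ of Step III. By Lemma \ref{basic}(ii), an $\A$-invariant subset of $Z$ is invariant under moving each coordinate separately along its orbit, so it is null or conull. If $\G$ is essentially free and $\Gamma=\A$, the two bounds on $H$ coincide almost surely. This gives the asserted list.

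If $\G$ is not essentially free, some ergodic measure $\eta$ is concentrated on points with non-trivial isotropy. Then $H=\St^0_\A(\{x\})$, with $x$ of law $\eta$, is an ergodic IRS with $\Fix(H)=\{x\}$. By Lemma \ref{basic}(ii), $H\ne\St_\A(\{x\})$. So this IRS is not on the list.
\end{proof}

\begin{remark}\label{nonfree}
Groupoids that are not essentially free arise, for instance, from the minimal actions in \cite{Jo}, which are topologically free but not essentially free. The last paragraph shows that for these, the lower bound in \cite[Theorem 1.3]{Z} must be read with germ stabilizers in place of pointwise stabilizers. In general, Theorem \ref{fullirs} says that $H$ is the preimage of a subgroup of the product of $Q$ with the isotropy groups at $x_1,\dots,x_k$. We do not classify these subgroups further.

For $\eta$ as in that paragraph, we also have $\varphi_\eta^0\ne\varphi_\eta$. Almost all extremal components of $\varphi^0_\eta$ restrict to $\eta$, so one of them restricts to $\eta$ and differs from $\varphi_\eta$. By the uniqueness in Theorem \ref{full}, it gives an indecomposable character of $\A$ that is not of the form \eqref{vershik}.
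\end{remark}

\section{Applications to branch groups}\label{sec:branch}

Let $\Gamma$ be a countable group of automorphisms of a spherically symmetric, locally finite rooted tree with Cantor boundary $X$. Let $\mathsf L_n$ be the $n$-th level, $X_v$ the cylinder of a vertex $v$, and $\lambda$ the uniform measure on $X$. A point $x$ is a \emph{density point} of a Borel set $S$ if $\lambda(S\cap X_v)/\lambda(X_v)\to1$ along the prefixes $v$ of $x$.

For $U$ clopen and $m$ large enough that $U$ is a union of level $m$ cylinders, put
\[
\Rist_m(U)=\prod_{v\in\mathsf L_m,\ X_v\subseteq U}R(X_v).
\]
The group $\Gamma$ is \emph{branch} if it is transitive on every level and every $\Rist_m(X)$ has finite index in $\Gamma$; see \cite{BGS}.

\subsection{Approximation of characters}

The approximations in Step III below adapt the ones used for IRSs in \cite[Section 6.1]{Z}. Passing to the closure of $\Gamma$ in Step II follows Bencs and T\'oth \cite{BT}.

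\begin{proof}[Proof of Theorem \ref{branch}]
Let $\chi=\tau\circ\pi$. For $U$ clopen, the projections $p(\Rist_m(U)')$ increase with $m$. Let $q_U$ be their supremum. For disjoint $U,V$ we have
\[
\Rist_m(U\cup V)'=\Rist_m(U)'\times\Rist_m(V)',
\]
so $q_{U\cup V}=q_Uq_V$. Lemma \ref{closedset} gives an invariant measure $\nu$ on $\K(X)$ with $q_U=[C\cap U=\emptyset]$.

\textbf{Step I} (Only the event $C\subseteq\Fix(g)$ contributes). Let $U=X_v$ with $v\in\mathsf L_n$. The stabilizer of $v$ is transitive on the level $m$ descendants of $v$. Its normal subgroup $\Rist_n(X)$ has finite index, and acts on these descendants through $R(U)$. So the orbits of $R(U)$ on them have equal size, and their number is bounded independently of $m$.

Hence, for each $k$ and all large $m$, every level $m$ cylinder in $U$ has $k$ disjoint $R(U)$-translates. It follows that $\Rist_m(U)'\le D_k(U)$, and so $p(D_k(U))\le q_U$ for all $k$.

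Given $g$, let $U_1,U_2,\dots$ be the maximal cylinders displaced by $g$. They partition $X\setminus\Fix(g)$. Let $e_j$ be the projection of the event that $C$ meets $U_j$ but no $U_i$ with $i<j$. This event is $R(U_j)$-invariant, and $e_j\le1-q_{U_j}$. Theorem \ref{main}, with $k\to\infty$, gives $\tau(e_j\pi(g))=0$. Summing over $j$,
\[
\chi(g)=\tau\big([C\subseteq\Fix(g)]\,\pi(g)\big).
\]

\textbf{Step II} (The boundary of $\Fix(g)$ is negligible). The closure of $\Gamma$ in the automorphism group of the tree preserves $\nu$ and $\lambda$, and is transitive on $X$. Therefore
\[
\nu\{C:\ x\in C\text{ and $x$ is not a density point of }C\}
\]
does not depend on $x$. Its $\lambda$-integral is $0$, by Fubini's theorem and the Lebesgue density theorem. So it vanishes for every $x$.

If $x\in\partial\Fix(g)$ and $x\in C\subseteq\Fix(g)$, then by hypothesis $x$ is not a density point of $C$. Since $\partial\Fix(g)$ is countable, Step I improves to
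\begin{equation}\label{interior}
\chi(g)=\tau\big([C\subseteq\operatorname{int}\Fix(g)]\,\pi(g)\big).
\end{equation}

\textbf{Step III} (Virtually abelian approximations). Let $n\le l\le m$. For $S\subseteq\mathsf L_n$, put $U_S=X\setminus\bigcup_{v\in S}X_v$. Let $e_S$ be the projection of the event that $C$ meets exactly those level $n$ cylinders indexed by $S$. Both $e_S$ and $p(\Rist_l(U_S)')$ commute with $\pi(R(U_S))$, and the latter lies in $\pi(R(U_S))''$. Their product $e_{S,l}$ is thus a projection commuting with $\pi(R(U_S))$. As $e_S\le q_{U_S}$, it increases to $e_S$ when $l\to\infty$.

On the subgroup $L_{S,m}=R(U_S)\times\Rist_m(X\setminus U_S)$, define
\[
f_S(ab)=\tau(e_{S,l}\pi(a)),\qquad a\in R(U_S),\quad b\in\Rist_m(X\setminus U_S).
\]
Extend $f_S$ by zero to $\Gamma$. It is positive definite, and $f_{hS}(hgh^{-1})=f_S(g)$. It is also constant on the cosets of $\Rist_m(X)'$. Hence
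\[
\Phi_{n,l,m}=\sum_{S\subseteq\mathsf L_n}f_S
\]
is a non-negative multiple of a character of the virtually abelian group $\Gamma/\Rist_m(X)'$.

The groups $L_{S,m}$ decrease to $R(U_S)$ as $m\to\infty$. Therefore
\[
\lim_{l\to\infty}\lim_{m\to\infty}\Phi_{n,l,m}(g)=\sum_{S:\ g\in R(U_S)}\tau(e_S\pi(g)).
\]
The sum of these $e_S$ is the projection of the event that $g$ is trivial on every level $n$ cylinder meeting $C$. By compactness of $C$, these events increase to $\{C\subseteq\operatorname{int}\Fix(g)\}$. By \eqref{interior}, $\chi$ lies in the pointwise closure of the functions $\Phi_{n,l,m}$. Since $\chi(id)=1$, it lies in the closure of their normalizations.

Finally, the indecomposable characters of a virtually abelian group are normalized traces of finite dimensional representations. Rational convex combinations of these are again of that form. By the Krein--Milman theorem, they are dense among the characters of that group.
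\end{proof}

\subsection{Examples to which Theorem \ref{branch} applies}

Write $g_v$ for the section of $g$ at $v$. An automorphism is \emph{bounded} if the number of non-trivial sections on a level is bounded independently of the level. It is \emph{finite-state} if it has finitely many distinct sections. Both properties pass to products and inverses.

\begin{proof}[Proof of Corollary \ref{grig}]
If $x\in\partial\Fix(g)$, then $g$ fixes every prefix $v$ of $x$, and $g_v\ne id$. So $\partial\Fix(g)$ is finite when $g$ is bounded. The relative measure of $\Fix(g)$ in $X_v$ is $\lambda(\Fix(g_v))<1$. If $g$ is finite-state, these numbers are bounded away from $1$, so $x$ is not a density point. Thus Theorem \ref{branch} applies to branch groups generated by bounded finite-state automorphisms. These groups are amenable by \cite{BKN}, and the criterion of \cite{HS} gives stability.

Now let $\omega$ contain each letter infinitely often. We use the following facts from \cite{Gr}; see also \cite{BGS} and \cite[Section 6.2]{Z}. The group $G_\omega$ is branch and has subexponential growth, hence is amenable. Its elements are bounded. For $g\in G_\omega$ and $n$ large, every section of $g$ on level $n$ is $id$, the root swap $a$, or one of $b_n,c_n,d_n$. Here $b_n=(\omega_n(b),b_{n+1})$, where $\omega_n(b)\in\{id,a\}$ equals $a$ for infinitely many $n$, and likewise for $c$ and $d$.

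Along a point $x\in\partial\Fix(g)$, the sections are non-trivial and have a fixed ray, so they are neither $id$ nor $a$. They therefore eventually follow one of the three sequences, say $(b_n)$. Whenever $\omega_n(b)=a$, we have $\lambda(\Fix(b_n))\le1/2$. So $x$ is not a density point of $\Fix(g)$, and we conclude as before.
\end{proof}

\end{document}
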